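\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\def\R{\mathbb R}
\def\S{\mathbb S}
\def\pa{\partial}
\def\ep{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{On small angle scattering and the rigidity of asymptotically flat manifolds without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} Let $(M,g)$ be a complete simply connected Riemannian manifold of dimension $n\ge3$ whose curvature satisfies
$$
|{\rm Rm}(x)|\le\beta\,(1+\dist(o,x))^{-2-\alpha}\eqno{(*)}
$$
for a point $o$ and some $\alpha>0$. We prove that if $M$ has no conjugate points, then it is the Euclidean space. Nothing is assumed about the sign of the curvature, its derivatives, or an expansion of $g$ at infinity. The statement is false for $\alpha=0$ and for $n=2$. We also prove that an asymptotically Euclidean metric on $\R^n$, $n\ge3$, which deflects no geodesic is flat. In particular, no nonzero potential, of short or long range, is transparent for the Newton equation at an energy above its supremum. The proof uses the idea behind the inverse scattering method of [R.~Novikov, 1999] and [Jollivet, 2007]: at small angles, scattering is given by an X-ray transform up to a quadratic error. We apply this idea at large impact parameters and iterate it, using an inversion estimate for the X-ray transform that loses only a logarithmic factor.

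\section{Introduction}

\noindent 1.1 {\it Manifolds without conjugate points}

Let $(M,g)$ be a smooth, complete, connected Riemannian manifold of dimension $n$, with unit tangent bundle $SM$ and base point $o$. All geodesics have unit speed. One says that $M$ has no conjugate points if no nonzero Jacobi field vanishes twice. If $M$ is also simply connected, then each exponential map is a diffeomorphism, and every geodesic minimizes the distance between any two of its points.

We study manifolds whose curvature decays faster than quadratically:
\begin{equation}
|{\rm Rm}(x)|\le\beta\,(1+\dist(o,x))^{-2-\alpha},\qquad x\in M,\label{decay}
\end{equation}
where $\alpha,\beta>0$. The condition gets weaker as $\alpha$ decreases, so we always take $\alpha\le1/2$. The problem is to decide whether a simply connected manifold without conjugate points that satisfies \eqref{decay} must be flat.

\vskip 4mm
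\noindent 1.2 {\it Scattering data}

An {\it asymptotic chart} is a $C^2$ diffeomorphism from the complement of a compact subset of $M$ onto a set $\{|x|>R_0\}\subset\R^n$, with $|x|$ comparable to $\dist(o,x)$ at infinity, in which the matrix of $g$ satisfies
\begin{equation}
|g-I|+|x|\,|\pa g|\le C|x|^{-\alpha}.\label{chart}
\end{equation}
In such a chart the geodesic equation is a Newton equation with a decaying force: $|\ddot\gamma|\le C|\gamma|^{-1-\alpha}$. Fix $\delta>0$. If $|\gamma(0)|$ is large enough and $\dot\gamma(0)$ makes an angle at least $\delta$ with $-\gamma(0)$, then
\begin{equation}
|\gamma(t)|\ge\kappa\,(|\gamma(0)|+t),\qquad|\dot\gamma(t)-\dot\gamma(0)|\le C|\gamma(0)|^{-\alpha},\qquad t\ge0,\label{out}
\end{equation}
with $\kappa,C>0$ depending on $\delta$. Indeed, as long as the first inequality holds, the second follows by integration, and it returns the first with a better constant.

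It follows that a geodesic which is unbounded as $t\to\pm\infty$ escapes to infinity and has a limit direction
$$
\theta_\pm=\lim_{t\to\pm\infty}\dot\gamma(t)\in\S^{n-1}.
$$
The set of initial vectors that escape in a given time direction is open. A geodesic that escapes in both directions is called {\it undeflected} if $\theta_+=\theta_-$.

\vskip 4mm
\noindent 1.3 {\it X-ray transform}

The X-ray transform of a field $h$ of symmetric matrices on $\R^n$ is
$$
Ph(\theta,x)=\int_\R h(x+t\theta)\,\theta\cdot\theta\,dt,\qquad\theta\in\S^{n-1},\ x\in\R^n.
$$
It vanishes on the symmetrized derivative of a compactly supported vector field, which is an infinitesimal change of coordinates. For compactly supported $h$ this is the whole kernel [Sh]. We need a quantitative form of this fact in the plane, and we prove it below (Lemma~\ref{planar}).

\vskip 4mm
\noindent 1.4 {\it Main results}

\begin{theorem}\label{main}
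Let $(M,g)$ be a complete simply connected Riemannian manifold of dimension $n\ge3$ without conjugate points. If \eqref{decay} holds for some $\alpha>0$, then $(M,g)$ is isometric to the Euclidean space $\R^n$.
\end{theorem}

The exponent and the restriction on the dimension are both sharp. Take $g=dr^2+\phi(r)^2g_{\S^{n-1}}$, where $\phi$ is smooth and convex, $\phi(r)=r$ near $0$, and $\phi'$ is a constant greater than $1$ for large $r$. This metric has nonpositive curvature, hence no conjugate points, and it is not flat. Its curvature is $O(r^{-2})$, and has compact support when $n=2$.

Theorem~\ref{main} has a counterpart in inverse scattering. No assumption on trapped geodesics is needed there.

\begin{theorem}\label{invis}
Let $g$ be a smooth Riemannian metric on $\R^n$, $n\ge3$, such that
\begin{equation}
|\pa^j(g-I)(x)|\le\beta(1+|x|)^{-\alpha-|j|},\qquad|j|\le2,\label{coord}
\end{equation}
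for some $\alpha>0$. If every geodesic that escapes in both directions is undeflected, then $(\R^n,g)$ is isometric to the Euclidean space.
\end{theorem}

\begin{corollary}\label{newton}
Let $n\ge3$ and let $V\in C^\infty(\R^n,\R)$ satisfy $|\pa^jV(x)|\le\beta(1+|x|)^{-\alpha-|j|}$ for $|j|\le2$ and some $\alpha>0$. Fix $E>\sup V$. Suppose that every solution of $\ddot x=-\nabla V(x)$ of energy $E$ that escapes in both directions has the same limit velocity at $t=-\infty$ and at $t=+\infty$. Then $V\equiv0$.
\end{corollary}

We do not treat the borderline condition $|{\rm Rm}|=o(\dist(o,x)^{-2})$, nor magnetic fields.

\vskip 4mm
\noindent 1.5 {\it Historical remarks}

Hopf [H] proved that a two-dimensional torus without conjugate points is flat. Burago and Ivanov [BI1] extended this to all dimensions. For metrics on $\R^n$ that are Euclidean outside a compact set, the same conclusion is due to Green and Gulliver [GG] when $n=2$ and to Croke [C] in general. In dimension two the noncompact problem has a sharp answer. Bangert and Emmerich [BE] showed that on a complete plane without conjugate points the area $A(r)$ of the discs around a point satisfies $\liminf A(r)/\pi r^2\ge1$, with equality only in the flat case. Their proof relies on the Gauss--Bonnet formula.

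For $n\ge3$, Theorem~\ref{main} was known under the stronger hypothesis of nonpositive curvature. In that case it is contained in the gap theorems of Greene and Wu [GW].

The closest earlier work is that of Guillarmou, Mazzucchelli and Tzou [GMT]. They prove flatness for metrics on $\R^n$ without conjugate points that are smooth up to the boundary of the radial compactification and Euclidean there to a prescribed integer order. Such a metric has a full expansion in powers of $1/|x|$. Its curvature is $O(|x|^{-3})$ or smaller, and all derivatives of the curvature decay accordingly. We know of no earlier result for $n\ge3$ that assumes only a power bound on the size of the curvature. Our general plan follows [C] and [GMT]: there is no deflection, the metric is Euclidean to high order at infinity, and volumes can then be compared. The new part is the middle step (Theorem~\ref{infinite}), for which no expansion and no spare derivatives are available.

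That step rests on the small angle analysis of Novikov [N] and Jollivet [J1]. They show that the leading term of the scattering data of a fast particle is the X-ray transform of the force, and they invert this transform. As noted in [J1, Section 3.1], the angles also become small at fixed speed when the impact parameter grows. This is the regime used here. We write the expansion in Hamilton--Jacobi form, see \eqref{f1} and \eqref{f2}.

Three other ideas are borrowed. Controlling the quadratic error of a linearized X-ray problem by interpolation goes back to Stefanov and Uhlmann [SU]. Distance-like functions serve as coordinates in [BI1] and [BI2]. The final comparison, by Santal\'o's formula and Besicovitch's argument, is the one used by Gromov [G].

Novikov conjectured that the scattering map at one large energy determines a short range potential ([N, Conjecture B]; see also [J2]). Corollary~\ref{newton} concerns the comparison with the zero potential. It holds at every energy above $\sup V$, allows long range potentials, and uses only the limit velocities.

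\vskip 4mm
\noindent 1.6 {\it Structure of the paper}

Section 2 introduces a family of solutions of the eikonal equation and states five lemmas. In Section 3 we deduce from them that $g$ is Euclidean to infinite order at infinity, and we prove the results of Section 1.4. The geometric Lemmas~\ref{jacobi} and \ref{eikonal} are proved in Section 4. The analytic Lemmas~\ref{planar}, \ref{diff} and \ref{linear} are proved in Section 5.

\section{Eikonal functions and X-ray estimates}

We write $\jp x=(1+|x|^2)^{1/2}$ and $\hat x=x/|x|$. In a chart, $\pa$ is the Euclidean gradient in $x$, while $\nabla$ always refers to $g$. Constants $C$ may depend on $(M,g)$, on the chart and on the exponents under discussion. They never depend on points, directions or planes. Jacobi fields are written in a parallel orthonormal frame.

\begin{lemma}\label{jacobi}
Assume \eqref{decay} and fix $\kappa>0$. Let $r$ be large enough, and let $\gamma$ be a geodesic with $\dist(o,\gamma(t))\ge\kappa(r+t)$ for $t\ge0$.
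\begin{itemize}
\item[(i)] For every Jacobi field $J$ along $\gamma$ the limit $q(J)=\lim_{t\to+\infty}J'(t)$ exists, and
\begin{equation}
|q(J)-J'(0)|\le C\big(r^{-1-\alpha}|J(0)|+r^{-\alpha}|J'(0)|\big).\label{J}
\end{equation}
\item[(ii)] In an asymptotic chart, the matrix of parallel transport from $\gamma(0)$ to $\gamma(t)$ converges as $t\to+\infty$, and its limit is $I+O(r^{-\alpha})$.
\end{itemize}
Moreover, in an asymptotic chart $\theta_+$ is a $C^1$ function on the set of vectors that escape as $t\to+\infty$. Its derivative along a variation of geodesics with Jacobi field $J$ is the vector with components $q(J)$ in the limit of the parallel frame.
\end{lemma}

\begin{lemma}\label{eikonal}
Let $(M,g)$ be as in Theorem~\ref{main}. After decreasing $\alpha$, there are an asymptotic chart and functions $b_\theta\in C^2(M)$, $\theta\in\S^{n-1}$, with the following properties.
\begin{itemize}
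\item[(i)] $b_\theta(o)=0$ and $b_{-\theta}=-b_\theta$. The map $(x,\theta)\mapsto\nabla b_\theta(x)$ is a $C^1$ bijection of $M\times\S^{n-1}$ onto $SM$. The integral curves of $\nabla b_\theta$ are geodesics.
\item[(ii)] For large $|x|$ and all $\theta$,
\begin{equation}
|\pa b_\theta-\theta|\le C|x|^{-\alpha},\qquad|\pa^2b_\theta|\le C|x|^{-1-\alpha},\qquad|\pa_\theta\pa b_\theta|\le C.\label{b}
\end{equation}
\end{itemize}
\end{lemma}

Call an asymptotic chart {\it admissible} if \eqref{b} holds in it. Suppose that $v$ is a $C^2$ vector field in an admissible chart, defined for large $|x|$, with
\begin{equation}
|\pa^jv|\le C|x|^{1-\alpha-|j|},\qquad|j|\le2.\label{v}
\end{equation}
After $v$ is cut off on a large ball, its Lipschitz constant is less than $1/2$. Hence $x+v(x)$ is a new chart near infinity. By the chain rule it is again admissible.

Fix an admissible chart. Let $\chi$ be a smooth function on $\R^n$ that is supported in the range of the chart and equals $1$ near infinity. On all of $\R^n$ define
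$$
u(x,\theta)=\chi(x)\big(b_\theta(x)-\theta\cdot x\big),\qquad h(x)=\chi(x)\big(g(x)^{-1}-I\big),
$$
\begin{equation}
f(x,\theta)=\theta\cdot\pa u(x,\theta)+\tfrac12\,h(x)\theta\cdot\theta.\label{f1}
\end{equation}
Then $u$ is odd in $\theta$, and
\begin{equation}
|\pa u|+|h|\le C\jp x^{-\alpha},\qquad|\pa^2u|+|\pa h|\le C\jp x^{-1-\alpha},\qquad|\pa_\theta\pa u|\le C.\label{apriori}
\end{equation}
For large $|x|$, the equation $|\nabla b_\theta|_g=1$ says that $f$ is quadratically small:
\begin{equation}
f=-\tfrac12\big(|\pa u|^2+2\,h\theta\cdot\pa u+h\,\pa u\cdot\pa u\big).\label{f2}
\end{equation}
Integrated along a line of direction $\theta$, the identities \eqref{f1} and \eqref{f2} say that the total change of the phase $u$ is $-\frac12Ph$ up to quadratic terms.

They also give $|h\theta\cdot\theta|\le C|\pa u(x,\theta)|$. A quadratic form is controlled by its values on the band
$$
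{\cal B}(e)=\{\theta\in\S^{n-1}:\ |\theta\cdot e|\le1/\sqrt2\},\qquad e\in\S^{n-1}.
$$
Therefore, for large $|x|$,
\begin{equation}
|h(x)|\le C\sup_{\theta\in{\cal B}(\hat x)}|\pa u(x,\theta)|.\label{hu}
\end{equation}

The letter $\Pi$ denotes a two-dimensional linear subspace of $\R^n$. Let $d_\Pi(x)$ be the Euclidean distance from the origin to the plane $x+\Pi$. For a function $\varphi$ on $\S^{n-1}$ we use the seminorm
$$
[\varphi]_\Pi=\inf_{\lambda\in\R^n}\ \sup_{\theta\in\Pi\cap\S^{n-1}}|\varphi(\theta)-\lambda\cdot\theta|.
$$
We abbreviate $u(x,\cdot)$ to $u(x)$.

\begin{lemma}\label{planar}
Let $R\ge2$. Let $U(y,\theta)$ be continuous on $\R^2\times\S^1$, of class $C^1$ in $y$ and odd in $\theta$. Let $K(y)$ be a continuous field of symmetric matrices. Suppose that both vanish for $|y|\ge R$, and put $F=\theta\cdot\pa U+K\theta\cdot\theta$. Assume that $F$ is $L$-Lipschitz in $(y,\theta)$, and that $\int_\ell|F(\cdot,\theta)|\le A$ for all lines $\ell$ and all $\theta$. Then, with an absolute constant $C$,
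$$
[U(0,\cdot)]_{\R^2}\le C\,(A+L/R)\log^2R.
$$
\end{lemma}

\begin{lemma}\label{diff}
For all $\Pi$, all $x,z\in\R^n$ and all $R\ge2+|z|$,
$$
[u(x+z)-u(x)]_\Pi\le C\big(A_\Pi(x,z)+(1+|z|)R^{-\alpha}\big)\log^2R.
$$
Here $A_\Pi(x,z)$ is the supremum of $\int_\ell|f(y+z,\theta)-f(y,\theta)|\,|dy|$ over all lines $\ell\subset x+\Pi$ and all unit vectors $\theta\in\Pi$.
\end{lemma}

\begin{lemma}\label{linear}
Let $\varphi$ be an odd function on $\S^{n-1}$ and let $\eta\ge0$.
\begin{itemize}
\item[(i)] Let $n\ge2$. If $[\varphi]_\Pi\le\eta$ for all $\Pi$, and $\varphi$ vanishes on an orthonormal basis, then $|\varphi|\le C\eta$.
\item[(ii)] Let $n\ge3$ and $e\in\S^{n-1}$. If $[\varphi]_\Pi\le\eta$ whenever $d_\Pi(e)\ge1/2$, then there is $\lambda\in\R^n$ such that $|\varphi(\theta)-\lambda\cdot\theta|\le C\eta$ on ${\cal B}(e)$.
\end{itemize}
The constants depend only on $n$.
\end{lemma}

\section{Small angle scattering and rigidity}

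\noindent 3.1 {\it Flatness to infinite order}

\begin{theorem}\label{infinite}
Let $(M,g)$ be as in Theorem~\ref{main}. There are an admissible chart and a continuous odd function $c$ on $\S^{n-1}$ such that, for every $m$, all $\theta$ and all large $|x|$,
\begin{equation}
|b_\theta(x)-c(\theta)-\theta\cdot x|+|\pa b_\theta(x)-\theta|+|g(x)-I|\le C_m|x|^{-m}.\label{fast}
\end{equation}
\end{theorem}

\begin{proof}
The pointwise bounds below are trivial on bounded sets, so we check them only for large $|x|$. We use repeatedly the following consequence of Taylor's formula and \eqref{apriori}. For a unit vector $e$ and $0<t\le\jp x/2$,
\begin{equation}
|e\cdot\pa u(x,\theta)|\le t^{-1}|u(x+te,\theta)-u(x,\theta)|+Ct\jp x^{-1-\alpha}.\label{taylor}
\end{equation}

\vskip 1mm
{\it Step 1. Reduction of the growth of $u$.} Let $e_1,\dots,e_n$ be the standard basis. By \eqref{b}, the field with components $b_{e_i}(x)-x_i$ satisfies \eqref{v}. We may therefore take $(b_{e_1},\dots,b_{e_n})$ as our admissible chart. Then
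\begin{equation}
u(x,e_i)=0,\qquad x\in\R^n,\ i=1,\dots,n.\label{gauge1}
\end{equation}
Consider the estimate
\begin{equation}
|u(x+z,\theta)-u(x,\theta)|\le C(1+|z|)^\sigma\quad\hbox{for all }x,z,\theta.\label{H}
\end{equation}
By \eqref{apriori} it holds for $\sigma=1-\alpha$. Suppose that it holds for some $\sigma\in[\alpha/4,1-\alpha]$, and put
$$
L=L(x)=\jp x^{(1+\alpha)/(2-\sigma)}.
$$
Then $1\le L\le\jp x$ and $L^{\sigma-2}=\jp x^{-1-\alpha}$. Using \eqref{taylor} with $t=L/2$, and then \eqref{hu}, we get $|\pa u|+|h|\le CL^{\sigma-1}$. Now \eqref{f2} and \eqref{apriori} give
\begin{equation}
|f|\le CL^{2\sigma-2}=CL^\sigma\jp x^{-1-\alpha},\qquad|\pa f|\le CL^{\sigma-1}\jp x^{-1-\alpha}.\label{fL}
\end{equation}
Let $\tau=\max(0,\sigma-\alpha/2)$, and suppose that $|y|\le|y+z|$. If $|z|\ge L(y)/2$, apply the first bound in \eqref{fL}, whose right side decreases with $|x|$. If $|z|<L(y)/2$, apply the second. In both cases
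$$
|f(y+z,\theta)-f(y,\theta)|\le C|z|^\tau L(y)^{\sigma-\tau}\jp y^{-1-\alpha}\le C|z|^\tau\jp y^{-1-\alpha/2}.
$$
If $|y|>|y+z|$, the same bound holds with $\jp{y+z}$ in place of $\jp y$. Hence $A_\Pi(x,z)\le C|z|^\tau$. Lemma~\ref{diff} with $R=(2+|z|)^{1/\alpha}$ yields
$$
[u(x+z)-u(x)]_\Pi\le C(1+|z|)^\tau\log^2(2+|z|)\quad\hbox{for all }\Pi.
$$
By \eqref{gauge1} and Lemma~\ref{linear}(i), estimate \eqref{H} holds with the new exponent $\tau+\alpha/4=\max(\alpha/4,\sigma-\alpha/4)$. After finitely many steps we reach $\sigma=\alpha/4$. Then \eqref{fL} gives
\begin{equation}
|f(x,\theta)|\le C\jp x^{-1-3\alpha/4}.\label{fint}
\end{equation}

\vskip 1mm
{\it Step 2. Moving a plane to infinity.} This step is valid in any admissible chart. Suppose that for some $\mu\ge3\alpha/4$,
\begin{equation}
\int_\ell|f(\cdot,\theta)|\le C\jp{d_\Pi(x)}^{-\mu}\quad\hbox{for all lines }\ell\subset x+\Pi\hbox{ and unit vectors }\theta\in\Pi.\label{Lmu}
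\end{equation}
Given $x$ and $y$, let $d=\min(d_\Pi(x),d_\Pi(y))$. Lemma~\ref{diff} with $R=(2+d+|x-y|)^{(1+\mu)/\alpha}$ gives
\begin{equation}
[u(y)-u(x)]_\Pi\le C\jp d^{-\mu}\log^2(2+d+|x-y|).\label{two}
\end{equation}
Let $d_\Pi(x)\ge1$, let $x^\perp$ be the component of $x$ orthogonal to $\Pi$, and put $x^{(k)}=x+(2^k-1)x^\perp$. Then $d_\Pi(x^{(k)})=|x^{(k+1)}-x^{(k)}|=2^kd_\Pi(x)$. Summing \eqref{two} over consecutive points, we get
$$
[u(x^{(k)})-u(x)]_\Pi\le C\,d_\Pi(x)^{-\mu+\alpha/4},
$$
uniformly in $k$. Consequently, if a bounded function $c$ satisfies
\begin{equation}
\lim_{k\to\infty}[u(x^{(k)})-c]_\Pi=0\quad\hbox{for all such }x\hbox{ and }\Pi,\label{limit}
\end{equation}
then the estimate
\begin{equation}
[u(x)-c]_\Pi\le C\jp{d_\Pi(x)}^{-m}\quad\hbox{for all }x\hbox{ and }\Pi\label{K}
\end{equation}
holds with $m=\mu-\alpha/4$. Points with $d_\Pi(x)<1$ are covered because $\pa u$ is bounded.

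\vskip 1mm
{\it Step 3. The constants $c(\theta)$.} We stay in the chart of Step 1. By \eqref{fint}, condition \eqref{Lmu} holds with $\mu=3\alpha/4$. Let $d\omega$ be the invariant probability measure on $\S^{n-1}$, and put
$$
c_k(\theta)=\int u(2^k\omega,\theta)\,d\omega,\qquad k\ge1.
$$
Since $\mu<1\le n-2$, the integral $\int d_\Pi(\omega)^{-\mu}d\omega$ is finite, and it does not depend on $\Pi$. So \eqref{two} gives $[c_{k+1}-c_k]_\Pi\le Ck^22^{-k\mu}$. By \eqref{gauge1} and Lemma~\ref{linear}(i), the $c_k$ converge uniformly to a continuous odd function $c$ with $c(e_i)=0$.

For fixed $x$ with $d_\Pi(x)\ge1$, apply \eqref{two} to the points $x^{(k)}$ and $2^k\omega$ and average in $\omega$. This gives $[u(x^{(k)})-c_k]_\Pi=O(k^22^{-k\mu})$, which proves \eqref{limit}. Thus \eqref{K} holds with $m=\alpha/2$. In particular, Lemma~\ref{linear}(i) shows that $u-c$ is bounded.

\vskip 1mm
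{\it Step 4. Decay in the impact parameter.} We pass to a chart built from directions far from the radial one. Choose a smooth function $\psi\ge0$, $\psi\not\equiv0$, supported in $[-1/2,1/2]$. For $e\in\S^{n-1}$ the matrix $\Sigma(e)=\int\psi(e\cdot\theta)\,\theta\otimes\theta\,d\theta$ is positive definite and smooth in $e$. Put
$$
v(x)=\Sigma(\hat x)^{-1}\int\psi(\hat x\cdot\theta)\big(u(x,\theta)-c(\theta)\big)\theta\,d\theta.
$$
This field is bounded and satisfies \eqref{v}. From now on we use the admissible chart $x+v(x)$, and we denote the new coordinates and the new functions again by $x,u,h,f$.

Near infinity, the change of chart subtracts $v\cdot\theta$ from $u$ and moves points by a bounded amount. So \eqref{K} still holds with $m=\alpha/2$. In place of \eqref{gauge1} we now have, for large $|x|$,
\begin{equation}
\int\psi(e(x)\cdot\theta)\big(u(x,\theta)-c(\theta)\big)\theta\,d\theta=0.\label{gauge2}
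\end{equation}
Here $e(x)$ is the direction of the point in the old chart. Since $e(x)-\hat x\to0$, the weight in \eqref{gauge2} is supported in ${\cal B}(\hat x)$ for large $|x|$.

Suppose that \eqref{K} holds for some $m>0$. We show that it holds for $m+3\alpha/4$. Let
$$
\rho=\rho(x,\theta)=|x-(x\cdot\theta)\theta|
$$
be the impact parameter of the line through $x$ with direction $\theta$.

By Lemma~\ref{linear}(ii), the function $u(x)-c$ is within $C|x|^{-m}$ of some $\lambda\cdot\theta$ on ${\cal B}(\hat x)$. By \eqref{gauge2}, $|\lambda|\le C|x|^{-m}$. Hence $|u(x)-c|\le C|x|^{-m}$ on ${\cal B}(\hat x)$.

For an arbitrary $\theta$, choose a unit vector $\nu$ orthogonal to $x$ and $\theta$, which is possible since $n\ge3$. Let $\Pi$ be spanned by $\theta$ and $\nu$. Then $d_\Pi(x)=\rho$. The vectors $(\theta\pm\nu)/\sqrt2$ form an orthonormal basis of $\Pi$ and lie in ${\cal B}(\hat x)$. So \eqref{K} gives
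\begin{equation}
|u(x,\theta)-c(\theta)|\le C\jp\rho^{-m}.\label{urho}
\end{equation}

Let $e$ be a unit vector. After replacing $e$ by $-e$ if necessary, $\rho(x+te,\theta)\ge\rho(x,\theta)$ for all $t\ge0$. Apply \eqref{taylor} with $t=\frac12\jp\rho^{-m/2}\jp x^{(1+\alpha)/2}$, and then \eqref{hu}. We obtain
\begin{equation}
|\pa u|^2\le C\jp\rho^{-m}\jp x^{-1-\alpha},\qquad|h|^2\le C\jp x^{-m-1-\alpha}.\label{hm}
\end{equation}
By \eqref{f2}, $|f|\le C\jp\rho^{-m}\jp x^{-1-\alpha}$. For $y\in x+\Pi$ and $\theta\in\Pi$ we have $|y|\ge\rho(y,\theta)\ge d_\Pi(x)$. Hence \eqref{Lmu} holds with $\mu=m+\alpha$. Condition \eqref{limit} follows from \eqref{K} itself. Step 2 now gives \eqref{K} with the exponent $m+3\alpha/4$.

By induction, \eqref{urho} and \eqref{hm} hold for every $m$. In particular $|g-I|\le C_m|x|^{-m}$ for every $m$.

\vskip 1mm
{\it Step 5. Nearly radial directions.} Put $w=u-c$. Any far point $x$ is within distance $|x|^{\alpha/2}$ of a point at which $\rho\ge|x|^{\alpha/2}$. By \eqref{apriori} and \eqref{urho}, $w(x,\theta)\to0$ as $|x|\to\infty$, uniformly in $\theta$.

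Since $w$ is odd in $\theta$, we may assume that $x\cdot\theta\ge0$. Let $m>1$. Along the half-line $x+t\theta$, $t\ge0$,
$$
\frac{dw}{dt}=db_\theta(\theta)-1\le|\theta|_g-1\le C_m(|x|+t)^{-m}.
$$
Therefore $w(x,\theta)\ge-C_m|x|^{1-m}$. Next let $\gamma$ be the integral curve of $\nabla b_\theta$ that starts at $x$. By \eqref{b}, $\dot\gamma=\theta+O(|\gamma|^{-\alpha})$, so $|\gamma(t)|\ge(|x|+t)/2$ for $t\ge0$. Along $\gamma$,
$$
\frac{dw}{dt}=1-\theta\cdot\dot\gamma\ge1-|\dot\gamma|\ge-C_m(|x|+t)^{-m}.
$$
Therefore $w(x,\theta)\le C_m|x|^{1-m}$. Thus $w$ decays faster than any power of $|x|$, uniformly in $\theta$. By \eqref{taylor} with $t=|x|^{-m}$, so does $\pa w$.
\end{proof}

\noindent 3.2 {\it Proof of Theorem~\ref{main}}

Take the chart of Theorem~\ref{infinite} and replace $b_\theta$ by $b_\theta-c(\theta)$. Let $\Omega_R$ be the compact domain obtained by removing $\{|x|>R\}$ from $M$, and let $\omega_n$ be the volume of the Euclidean unit ball. We write $\ep_R$ for any quantity that is $O(R^{-m})$ for every $m$, uniformly in the other variables.

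Every geodesic leaves $\Omega_R$. Hence Santal\'o's formula [Sa] applies:
\begin{equation}
n\omega_n\vol(\Omega_R)=\int_{\pa\Omega_R}\int_{\{\xi\in S_xM:\ g(\xi,\nu)>0\}}T(x,\xi)\,g(\xi,\nu)\,d\xi\,dA(x).\label{santalo}
\end{equation}
Here $\nu$ is the inward unit normal, and $T(x,\xi)$ is the time at which the geodesic with initial vector $\xi$ first returns to $\pa\Omega_R$.

Let $x'$ be the point of return, and put $l=|x'-x|>0$ and $e=(x'-x)/l$. By Lemma~\ref{eikonal}, $\xi=\nabla b_\theta(x)$ for some $\theta$. By \eqref{fast}, $\xi=\theta+\ep_R$. The function $b_\theta$ grows at unit rate along this geodesic, and $b_e$ is $1$-Lipschitz. So
$$
T=b_\theta(x')-b_\theta(x)=l\,\theta\cdot e+\ep_R,\qquad T\ge b_e(x')-b_e(x)=l+\ep_R.
$$
It follows that $l(1-\theta\cdot e)=\ep_R$. Since $l\le2R$, this gives $x'=x+l\theta+\ep_R$. From $|x'|=|x|$ we get $l^2+2l\,x\cdot\theta=\ep_R$, and so $l\le2|x\cdot\theta|+\ep_R$. Therefore
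$$
T(x,\xi)\le2|x\cdot\xi|+\ep_R.
$$
Up to $\ep_R$, the right side is the length of the Euclidean chord from $x$ in the direction $\xi$. Also $g=I+\ep_R$ on $\pa\Omega_R$. Comparing \eqref{santalo} with the same formula for the Euclidean ball, we obtain
\begin{equation}
\vol(\Omega_R)\le\omega_nR^n+\ep_R.\label{upper}
\end{equation}

Now consider $\Psi=(b_{e_1},\dots,b_{e_n}):M\to\R^n$. Its components have unit gradients. By Hadamard's inequality its Jacobian satisfies $|\det d\Psi|\le1$, with equality exactly where the gradients are orthonormal. On $\pa\Omega_R$ we have $\Psi(x)=x+\ep_R$. By degree theory, $\Psi(\Omega_R)$ contains a ball of radius $R-\ep_R$. Together with \eqref{upper} this gives
$$
\int_{\Omega_R}\big(1-|\det d\Psi|\big)\,d\vol\le\ep_R.
$$
The integrand is continuous and nonnegative. Letting $R\to\infty$, we see that it vanishes identically. So $\Psi$ is a local isometry. Since $M$ is complete, $\Psi$ is a covering of $\R^n$, and hence an isometry.\hfill$\Box$

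\vskip 4mm
\noindent 3.3 {\it Proof of Theorem~\ref{invis} and Corollary~\ref{newton}}

Condition \eqref{coord} implies completeness and \eqref{decay}, and the standard coordinates form an asymptotic chart. By Theorem~\ref{main}, it is enough to show that every geodesic is minimizing.

First let $\gamma$ escape in both directions, with $\theta_+=\theta_-=\theta$. Put $p=\gamma(-T)$ with $T$ large, so that $-\hat p$ and $\dot\gamma(-T)$ are close to $\theta$. Let $\sigma$ be a limit of minimizing segments $\sigma_k$ from $p$ to $\gamma(k)$, as $k\to\infty$ along a subsequence. Then $\sigma$ is minimizing on $[0,\infty)$. For large $s$, the velocity of $\sigma_k$ varies by $O(s^{-\alpha})$ after time $s$, uniformly in $k$. Since the direction of $\gamma(k)$ tends to $\theta$, we get $\theta_+(\sigma)=\theta$.

If $\dot\sigma(0)$ made an angle at least $1/20$ with $-p$, then \eqref{out} would give $\dot\sigma(0)=\theta+O(|p|^{-\alpha})$, which is impossible for large $T$. So both $\dot\sigma(0)$ and $\dot\gamma(-T)$ lie in the cap of vectors at $p$ that make an angle less than $1/10$ with $-p$.

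By \eqref{out}, every vector of this cap escapes as $t\to-\infty$. By Lemma~\ref{jacobi}, applied to the reversed geodesics, the differential of $\theta_-$ on the cap differs from that of the inclusion into $\R^n$ by $O(|p|^{-\alpha})$. So $\theta_-$ is injective on the cap when $T$ is large. By hypothesis,
$$
\theta_-(\sigma)=\theta_+(\sigma)=\theta=\theta_-(\gamma).
$$
Hence $\sigma(t)=\gamma(t-T)$. As $T$ can be taken arbitrarily large, $\gamma$ is minimizing on $\R$.

Now let ${\cal O}\subset SM$ be the nonempty open set of vectors that escape as $t\to-\infty$. Let $W_k\subset{\cal O}$ consist of the vectors whose forward geodesic stays in $\{|x|\le k\}$. This set has finite Liouville measure, and the time-one map $\phi$ of the geodesic flow sends it into itself and preserves the measure. So $W_k$ has the same measure as $\bigcap_{j\ge0}\phi^j(W_k)$. This intersection is empty, because its elements would not escape as $t\to-\infty$.

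Thus almost every vector of ${\cal O}$ escapes in both directions, and so generates a minimizing geodesic. A limit of minimizing geodesics is minimizing, and a minimizing geodesic escapes in both directions. It follows that ${\cal O}$ is closed. Hence ${\cal O}=SM$, and all geodesics are minimizing. This proves Theorem~\ref{invis}.

For Corollary~\ref{newton}, note that $E>0$. The trajectories of energy $E$ are reparametrized geodesics of the Jacobi metric $g=(1-V/E)I$, which satisfies \eqref{coord}. By Theorem~\ref{invis}, $g$ is flat. The vanishing of its scalar curvature means that $(1-V/E)^{(n-2)/4}$ is harmonic on $\R^n$. This function tends to $1$ at infinity, so it is constant and $V\equiv0$.\hfill$\Box$

\section{Proof of Lemmas~\ref{jacobi} and \ref{eikonal}}

\noindent 4.1 {\it Proof of Lemma~\ref{jacobi}}

The Jacobi equation reads $J''+{\cal R}J=0$, with $|{\cal R}(t)|\le C(r+t)^{-2-\alpha}$. Let $N(t)=\sup_{[0,t]}|J'|$. Then $|J(s)|\le|J(0)|+sN(t)$ for $s\le t$, and so
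$$
|J'(t)-J'(0)|\le\int_0^t|{\cal R}J|\,ds\le C\big(r^{-1-\alpha}|J(0)|+r^{-\alpha}N(t)\big).
$$
For large $r$ this gives $N(t)\le2|J'(0)|+Cr^{-1-\alpha}|J(0)|$. Hence ${\cal R}J$ is integrable and \eqref{J} holds. Part (ii) follows because the Christoffel symbols along $\gamma$ are $O((r+t)^{-1-\alpha})$.

Near an escaping vector, \eqref{out} shows that these estimates hold uniformly from some time on. So the maps $\xi\mapsto\gamma_\xi(t)/t$ converge locally uniformly to $\theta_+$ as $t\to+\infty$. Their derivatives are the coordinate vectors of $J(t)/t$. By (i) and (ii), these converge locally uniformly to the vector with components $q(J)$ in the limit frame. This proves the last assertion.\hfill$\Box$

\vskip 4mm
\noindent 4.2 {\it Jacobi fields and the asymptotic chart}

In the rest of this section $(M,g)$ is as in Theorem~\ref{main}. Every geodesic is minimizing, so $\dist(o,\gamma(t))\ge|t|-\dist(o,\gamma(0))$. Thus Lemma~\ref{jacobi} applies to every geodesic from any large time $t$ on, with $r=t$.

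If $q(J)=0$, then \eqref{J} gives $|J'(t)|\le Ct^{-1-\alpha}|J(t)|$ for large $t$. In that case
\begin{equation}
J(t)=O(1),\qquad J'(t)=O(t^{-1-\alpha})\qquad\hbox{as }t\to+\infty.\label{stable}
\end{equation}
We claim that
\begin{equation}
J(0)=0\ \hbox{ and }\ q(J)=0\quad\Longrightarrow\quad J\equiv0.\label{nozero}
\end{equation}
The index form ${\cal I}(Y,Z)=\int(Y'\cdot Z'-{\cal R}Y\cdot Z)\,dt$ is nonnegative on compactly supported fields, because $\gamma$ is minimizing. Let $Y_T$ equal $J$ on $[0,T]$, equal $(2-t/T)J(T)$ on $[T,2T]$, and vanish elsewhere. By \eqref{stable},
$$
{\cal I}(Y_T,Y_T)=J'(T)\cdot J(T)+O(1/T)\to0.
$$
Fix a compactly supported $Z$ with $Z(0)=J'(0)$. For large $T$ we have ${\cal I}(Y_T,Z)=-|J'(0)|^2$. The Cauchy--Schwarz inequality for ${\cal I}$ forces $J'(0)=0$, which proves \eqref{nozero}.

For a geodesic issuing from $o$, let $D(t)$ be the matrix of normal Jacobi fields with $D(0)=0$ and $D'(0)=I$. By Lemma~\ref{jacobi}, $D(t)/t$ converges uniformly in the initial direction. By \eqref{nozero} the limit is invertible. Hence $\det D(t)\ge c_0t^{n-1}$ for large $t$, and $\vol B(o,t)\ge c_1t^n$ for $t\ge1$, with $c_0,c_1>0$.

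We can now use the following theorem of Bando, Kasue and Nakajima [BKN, Theorem 1.1]. {\it Let $M$ be a complete Riemannian manifold of dimension $n\ge3$ with one end. Assume \eqref{decay} and $\vol B(o,t)\ge c_1t^n$ for $t\ge1$. Then the complement of a compact set is diffeomorphic to $\{|x|>R_0\}/\Gamma$, where $\Gamma\subset O(n)$ is a finite group acting freely, and the lifted metric satisfies \eqref{chart} with some positive exponent.}

Our manifold is diffeomorphic to $\R^n$, $n\ge3$. So it has one end and is simply connected at infinity, and $\Gamma$ is trivial. After decreasing $\alpha$ we have an asymptotic chart.

\vskip 4mm
\noindent 4.3 {\it Proof of Lemma~\ref{eikonal}}

We first show that no geodesic is deflected. Join two points of the chart by a Euclidean segment, making a bounded detour around the compact part of $M$ if necessary. By \eqref{chart}, this gives $\dist(x,y)\le|x-y|+C(1+|x-y|)^{1-\alpha}$. Since $\gamma(\pm t)=\pm t\theta_\pm+o(t)$ as $t\to+\infty$, we get
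$$
2t=\dist(\gamma(-t),\gamma(t))\le t\,|\theta_++\theta_-|+o(t).
$$
So $\theta_+=\theta_-$. Equivalently, $\theta_+(-\xi)=-\theta_+(\xi)$ for all $\xi\in SM$.

By Lemma~\ref{jacobi} and \eqref{nozero}, the map $\theta_+:S_xM\to\S^{n-1}$ is a local $C^1$ diffeomorphism for each $x$. It is therefore a covering, and it is a diffeomorphism because $n\ge3$. Denote its inverse by $\theta\mapsto X_\theta(x)$. By the implicit function theorem, $X_\theta(x)$ is $C^1$ in $(x,\theta)$. We have $X_{-\theta}=-X_\theta$. Since $\theta_+$ is constant along the geodesic flow, the integral curves of $X_\theta$ are geodesics.

Fix $\theta$ and $\zeta\in T_xM$. Moving the initial point of an integral curve in the direction $\zeta$ produces a Jacobi field with
\begin{equation}
J(0)=\zeta,\qquad J'(0)=\nabla_\zeta X_\theta,\qquad q(J)=0.\label{var}
\end{equation}
For two such fields, the Wronskian $J_1'\cdot J_2-J_1\cdot J_2'$ is constant, and it tends to $0$ by \eqref{stable}. So $\nabla X_\theta$ is symmetric. As $M$ is simply connected, $X_\theta=\nabla b_\theta$ for a unique $b_\theta\in C^2(M)$ with $b_\theta(o)=0$. This proves (i).

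To prove (ii), let $r=\dist(o,x)$ be large, and let $\gamma$ be the geodesic with $\dot\gamma(0)=X_\theta(x)$. At least one half of $\gamma$ stays outside $B(o,r/3)$. Otherwise two points of this ball would be joined by a minimizing geodesic of length at least $4r/3$. Replacing $\theta$ by $-\theta$ if necessary, we may assume that this is the half $t\ge0$. On it,
$$
\dist(o,\gamma(t))\ge\max(r/3,\,t-r)\ge(r+t)/7,
$$
so Lemma~\ref{jacobi} applies. It has three consequences.
\begin{itemize}
\item Part (ii), applied to the parallel field $\dot\gamma$, gives $X_\theta(x)=\theta+O(r^{-\alpha})$.
\item Estimate \eqref{J}, applied to \eqref{var}, gives $|\nabla X_\theta|\le Cr^{-1-\alpha}$.
\item Varying $\theta$ at unit speed with $x$ fixed produces a Jacobi field with $J(0)=0$ and $|q(J)|=1$, whose initial derivative is the derivative of $X_\theta(x)$. So \eqref{J} gives $|\pa_\theta X_\theta|\le C$.
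\end{itemize}
In view of \eqref{chart}, these three bounds imply \eqref{b}.\hfill$\Box$

\section{Proof of Lemmas~\ref{planar}, \ref{diff} and \ref{linear}}

\noindent 5.1 {\it Proof of Lemma~\ref{planar}}

In this proof a hat denotes the Fourier transform in the space variable. For $\omega\in\S^1$ let $\omega^\perp$ be its rotation by $\pi/2$. For $s\in\R$,
\begin{equation}
is(\omega\cdot\theta)\,\widehat U(s\omega,\theta)+\widehat K(s\omega)\theta\cdot\theta=\widehat F(s\omega,\theta).\label{four}
\end{equation}
The choice $\theta=\omega^\perp$ gives $\widehat K(s\omega)\omega^\perp\cdot\omega^\perp=\widehat F(s\omega,\omega^\perp)$. For any unit vector $\theta$,
$$
\widehat K\theta\cdot\theta-\widehat K\omega^\perp\cdot\omega^\perp=(\omega\cdot\theta)\,\Lambda\cdot\theta,
$$
where the vector
$$
\Lambda=(\widehat K\omega\cdot\omega-\widehat K\omega^\perp\cdot\omega^\perp)\,\omega+2(\widehat K\omega\cdot\omega^\perp)\,\omega^\perp
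$$
is bounded in $(s,\omega)$ and does not depend on $\theta$. Introduce the difference of X-ray transforms
$$
\Phi_{\omega,\theta}(t)=\int_\R\big(F(t\omega+t'\omega^\perp,\theta)-F(t\omega+t'\omega^\perp,\omega^\perp)\big)\,dt'.
$$
Its one-dimensional Fourier transform is $\widehat F(s\omega,\theta)-\widehat F(s\omega,\omega^\perp)$. So, for $\omega\cdot\theta\ne0$, equation \eqref{four} becomes
\begin{equation}
is\,\widehat U(s\omega,\theta)=\frac{\widehat\Phi_{\omega,\theta}(s)}{\omega\cdot\theta}-\Lambda\cdot\theta.\label{key}
\end{equation}

For $\delta>0$ put
$$
U_\delta(\theta)=\frac1{8\pi^2}\int_{\S^1}\int_\R e^{-\delta s^2}\,\widehat U(s\omega,\theta)\,|s|\,ds\,d\omega,
$$
where $d\omega$ is arc length. This is a Gaussian average of $U(\cdot,\theta)$ around the origin, so $U_\delta\to U(0,\cdot)$ uniformly as $\delta\to0$. Let ${\cal H}$ be the Hilbert transform, with multiplier $-i\,{\rm sign}\,s$. Let $G_\delta$ be the Gaussian probability density with Fourier transform $e^{-\delta s^2}$. By \eqref{key},
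$$
U_\delta(\theta)=\lambda_\delta\cdot\theta+\frac1{4\pi}\int_{\S^1}\frac{(G_\delta*{\cal H}\Phi_{\omega,\theta})(0)}{\omega\cdot\theta}\,d\omega
$$
for some vector $\lambda_\delta$. Taking real parts and letting $\delta\to0$, we get
\begin{equation}
[U(0,\cdot)]_{\R^2}\le\frac1{4\pi}\sup_\theta\int_{\S^1}\frac{\|{\cal H}\Phi_{\omega,\theta}\|_\infty}{|\omega\cdot\theta|}\,d\omega.\label{inv}
\end{equation}

Put $a=|\omega\cdot\theta|$ and $\Phi=\Phi_{\omega,\theta}$. The function $F$ is even in $\theta$, and $\theta$ is within distance $2a$ of one of the vectors $\pm\omega^\perp$. Hence $\Phi$ is supported in $[-R,R]$, it is $CRL$-Lipschitz, and
$$
\|\Phi\|_\infty\le C\min(A,\,RLa).
$$
Split the integral
$$
{\cal H}\Phi(t)=\frac1\pi\int_0^\infty\frac{\Phi(t-s)-\Phi(t+s)}s\,ds
$$
at $s=aR^{-2}$. Use the Lipschitz bound below this point, and the bounds on the size and support of $\Phi$ above it. This gives
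$$
\|{\cal H}\Phi\|_\infty\le CaL/R+C\min(A,\,RLa)\log(3R^3/a).
$$
Insert this in \eqref{inv}. The first term contributes at most $CL/R$. The second contributes at most $C(L/R)\log R$ from the set $a\le R^{-2}$, and at most $CA\log^2R$ from the set $a>R^{-2}$.\hfill$\Box$

\vskip 4mm
\noindent 5.2 {\it Proof of Lemma~\ref{diff}}

Identify $\Pi$ with $\R^2$. Fix a smooth cutoff $\zeta$ on $\R^2$, with $0\le\zeta\le1$ and $\zeta(0)=1$, supported in the unit disc. For a function $\varphi$ on $\R^n$ and $y\in\Pi$ write $\Delta\varphi(y)=\varphi(x+z+y)-\varphi(x+y)$. Apply Lemma~\ref{planar} to
$$
U=\zeta(y/R)\,\Delta u,\qquad K=\tfrac12\,\zeta(y/R)\,\Delta h,
$$
with $\theta$ and the quadratic form $\Delta h$ restricted to $\Pi$. By \eqref{f1},
$$
F=\zeta(y/R)\,\Delta f+R^{-1}(\theta\cdot\pa\zeta)(y/R)\,\Delta u.
$$
By \eqref{apriori}, $f$ is bounded and Lipschitz in $(x,\theta)$. Moreover $|\pa\Delta u|\le C$ and $|\Delta u|+|\pa_\theta\Delta u|\le C|z|\le CR$. So $F$ is Lipschitz with a constant independent of $x$, $z$, $\Pi$ and $R$.

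The line integrals of the modulus of the first term of $F$ are at most $A_\Pi(x,z)$. For the second term, use
$$
|\Delta u(y,\theta)|\le C|z|\int_0^1\jp{x+y+sz}^{-\alpha}\,ds.
$$
The integral of $\jp\cdot^{-\alpha}$ over any segment of length at most $2R$ is at most $CR^{1-\alpha}$. So the line integrals of the modulus of the second term are at most $C|z|R^{-\alpha}$. Since $R^{-1}\le R^{-\alpha}$, Lemma~\ref{planar} gives the claim.\hfill$\Box$

\vskip 4mm
\noindent 5.3 {\it Proof of Lemma~\ref{linear}}

Extend $\varphi$ to $\R^n$ so that $\varphi(ta)=t\varphi(a)$ for all real $t$. If $a,a'\in\Pi$ and $[\varphi]_\Pi\le\eta$, then
\begin{equation}
|\varphi(a+a')-\varphi(a)-\varphi(a')|\le2\eta\,(|a|+|a'|).\label{add}
\end{equation}
To obtain (i), expand a unit vector in the given basis and apply \eqref{add} $n-1$ times.

For (ii), let $e_1,\dots,e_{n-1}$ be an orthonormal basis of $e^\perp$. After subtracting a linear function, we may assume that $\varphi$ vanishes at these vectors and at $e+e_1$. Every plane $\Pi\subset e^\perp$ has $d_\Pi(e)=1$. So (i), applied in $e^\perp$, gives
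\begin{equation}
|\varphi(a)|\le C\eta|a|,\qquad a\in e^\perp.\label{equator}
\end{equation}
Let $a\ne a'$ be points of $e^\perp$, and suppose that the line through them is at distance $s\ge1/\sqrt2$ from the origin. The plane $\Pi$ spanned by $e+a$ and $e+a'$ then has $d_\Pi(e)=s/\sqrt{1+s^2}>1/2$. By \eqref{add} and \eqref{equator},
$$
|\varphi(e+a')-\varphi(e+a)|\le C\eta\,(1+|a|+|a'|).
$$
Since $\dim e^\perp\ge2$, any $a\in e^\perp$ with $|a|\ge1$ can be joined to $e_1$ by at most three such segments. The first is tangent to the unit sphere of $e^\perp$, and the others are chords of this sphere subtending angles at most $\pi/2$. Hence $|\varphi(e+a)|\le C\eta|a|$ for $|a|\ge1$. Every $\theta\in{\cal B}(e)$ either lies in $e^\perp$ or is a multiple of such a vector $e+a$. So $|\varphi|\le C\eta$ on ${\cal B}(e)$.\hfill$\Box$

\end{document}
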